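\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}{Theorem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Amp}{\mathrm{Amp}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Or}{\mathrm{O}}

\title{Real hyperbolic lattices in the plane Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
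We determine the integers $n\ge 2$ for which a lattice of $\SO(n,1)$ is isomorphic to a discrete non-elementary subgroup of the plane Cremona group. Over every algebraically closed field $k$, these are exactly the integers $n\le 9$, so that the examples given by Coble surfaces have the largest possible dimension.

Discreteness is automatic if $k=\overline{\FF}_p$. In general, we prove that a lattice of dimension $n\ge 10$ with a non-elementary embedding must have a subgroup of cohomological dimension at least $n-2$ which embeds into $\PGL_2(k)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lattices in the Cremona group}
Let $k$ be an algebraically closed field and let $\Bir(\PP^2)$ be the group of birational transformations of the projective plane over $k$. It contains $\PGL_3(k)$ and the \emph{de Jonqui\`eres group}
$$J=\PGL_2(k(x))\rtimes \PGL_2(k),$$
which is the stabiliser of a pencil of lines. It also acts by isometries on an infinite-dimensional real hyperbolic space $\HH^\infty$, the Picard--Manin space \cite{Can}. The class $\ell$ of a line is a point of $\HH^\infty$, and
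$$\cosh \mathrm{dist}(\ell,g\ell)=\deg(g)\quad\text{for } g\in \Bir(\PP^2).$$
A subgroup of $\Bir(\PP^2)$ is \emph{non-elementary} if it has no finite orbit in $\HH^\infty\cup\partial\HH^\infty$. We call it \emph{discrete} if it has only finitely many elements of each degree, that is, if its action on $\HH^\infty$ is metrically proper.

The birational form of Zimmer's program asks which lattices of Lie groups embed into $\Bir(\PP^2)$. Over $\CC$, this is understood for lattices with property~(T), by the work of D\'eserti \cite{Des} and Cantat \cite{Can}, and for all irreducible lattices of higher rank, by the work of Zhao \cite{Zha}. None of these has a non-elementary embedding. There remains the problem, left open in \cite{Can}, of the lattices of $\SO(n,1)$ and $\SU(n,1)$ (see \cite[\S 1.2]{DP}). Delzant and Py \cite{DP} proved that cocompact lattices of $\SU(n,1)$ have no non-elementary embedding if $n\ge 2$.

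The real hyperbolic case is different. The blow-up of the ten nodes of a general rational sextic is a \emph{Coble surface}, and its automorphism group is a lattice of $\Or(9,1)$ (\cite{Cob}, \cite{CD}). This gives discrete non-elementary embeddings up to dimension $9$. To our knowledge, no upper bound on the dimension was known for such embeddings. The geometry of $\HH^\infty$ alone cannot give one, since this space contains $\HH^n$ for every $n$.

\subsection{The results}
Our main result says that Coble surfaces are extremal.

\begin{theorem}\label{Thm:Nine}
Let $n\ge 2$. The following conditions are equivalent:
\begin{enumerate}
\item some lattice of $\SO(n,1)$ is isomorphic to a discrete non-elementary subgroup of $\Bir(\PP^2)$;
\item $n\le 9$.
\end{enumerate}
Such a lattice is never cocompact if $n=9$, and can be chosen cocompact if $n\le 4$. If $k=\overline{\FF}_p$, the same statements hold without the word ``discrete''.
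\end{theorem}

The upper bounds come from the next theorem, in which nothing is assumed about the embedding. We write $\FF_1$ for the blow-up of a point of $\PP^2$.

\begin{theorem}\label{Thm:General}
Let $\Gamma\subset \Bir(\PP^2)$ be isomorphic to a lattice of $\SO(n,1)$. Assume that $n\ge 10$, or that $n=9$ and the lattice is cocompact. Then one of the following holds.
\begin{enumerate}
\item[(a)] A finite index subgroup of $\Gamma$ is conjugate to a subgroup of $\PGL_3(k)$ or of~$J$.
\item[(b)] The group $\Gamma$ has a torsion-free subgroup $C$ which is conjugate to a subgroup of $\Aut(\FF_1)$ or of $\Aut(\PP^1\times\PP^1)$, is not virtually solvable, and has cohomological dimension at least $n-2$ $($at least $n-1$ in the cocompact case$)$. Moreover, $C$ is isomorphic to a subgroup of $\PGL_2(k)$.
\end{enumerate}
\end{theorem}

We do not decide whether (a) or (b) can occur, so elementary embeddings and indiscrete ones are not ruled out. Both cases lead to a question on linear groups: can a hyperbolic lattice of large dimension, or a large subgroup of it, embed abstractly into $\PGL_2(k)$? This is unknown even for Coble's lattice, where a positive answer is predicted by Coble's conjecture that the action on the sextic is faithful (see \cite{Pie}). We also leave open the existence of cocompact examples in Theorem~\ref{Thm:Nine} for $5\le n\le 8$.

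The bound $9$ comes from the fact that a del Pezzo surface has Picard rank at most~$9$. Lamy and Zimmermann \cite{LZ} encoded the Sarkisov links and their relations in a simply connected complex, and He \cite{He} constructed a contractible complex which also contains the higher syzygies. For rational surfaces, conic bundles make this complex infinite-dimensional. We replace all the conic bundles defining the same pencil by one vertex, as in the $2$-complex of Wright \cite{Wri}. The result is a contractible complex of dimension $8$ (Section~\ref{Sec:Complex}). We then locate the fundamental class of a hyperbolic manifold among the stabilisers of its simplices (Section~\ref{Sec:Lattice}).

Our proof of contractibility is direct. It decomposes the ample cone according to the outcome of the minimal model program, an idea used for the Sarkisov program in \cite{HM} and \cite{Kal}; compare also the Voronoi cells of \cite{Lon}.

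\section{Reminders on rational surfaces}

A \emph{marked surface} is a smooth projective surface $Y$ together with a birational map $Y\dashrightarrow \PP^2$, up to isomorphisms which respect these maps. The group $\Bir(\PP^2)$ acts on marked surfaces by changing the marking, and the stabiliser of $Y$ is identified with $\Aut(Y)$. We say that $Y$ \emph{dominates} $S$ if the induced map $Y\dashrightarrow S$ is a morphism. Finitely many marked surfaces are always dominated by a common one.

If $Y$ dominates $S$, we view $\Pic(S)$ as a sublattice of $\Pic(Y)$ by pull-back. The union of all these lattices has an intersection form, invariant under $\Bir(\PP^2)$, and $\HH^\infty$ is the hyperbolic space of its real completion. We refer to \cite[Chapter 1]{KM} for the criteria of Nakai and Kleiman and for the cone theorem, all valid for smooth surfaces in any characteristic.

\begin{definition}
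A \emph{line class} is the class of a line on a marked surface isomorphic to $\PP^2$. A \emph{fibre class} is the class of a fibre of a morphism $Y\to \PP^1$ with general fibre $\PP^1$, where $Y$ is a marked surface. Both are called \emph{Mori classes}. The \emph{weight} $w(m)$ of a Mori class $m$ is $3$ in the first case and $2$ in the second.
\end{definition}

We write $\M(Y)$ for the set of Mori classes which belong to $\Pic(Y)$. It is not empty, because $Y$ dominates a plane or a Hirzebruch surface.

\begin{lemma}\label{Lem:Mori}
Let $Y$ be a marked surface.
\begin{enumerate}
\item If $\Pic(Y)$ contains an ample class of a marked surface $S$, then $Y$ dominates~$S$.
\item Each $m\in \M(Y)$ is nef on $Y$ and satisfies $-K_Y\cdot m=w(m)$.
\item If $m,m'\in\M(Y)$ are distinct, then $m\cdot m'\ge 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Y'$ dominate $Y$ and $S$. A curve contracted by $Y'\to Y$ is orthogonal to $\Pic(Y)$, hence to an ample class of $S$, so it is contracted by $Y'\to S$. The latter morphism therefore factors through $Y$.

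(2) Choose $Y'$ dominating $Y$, on which $m$ is defined by a morphism to $\PP^2$ or $\PP^1$. Then $m$ is nef on $Y'$, hence on $Y$, and adjunction gives $-K_{Y'}\cdot m=w(m)$. The class $K_{Y'}-K_Y$ is orthogonal to $\Pic(Y)$, which gives the formula.

(3) The two classes are nef and non-zero. If $m\cdot m'=0$, the Hodge index theorem shows that they are isotropic and proportional. They are then fibre classes, and are equal by (2).
\end{proof}

By Lemma~\ref{Lem:Mori}(1), a line class determines its marked plane, so its stabiliser is conjugate to $\PGL_3(k)$. A fibre class determines its fibration, which is given by the complete linear system. By Tsen's theorem this fibration is birational to a pencil of lines, so the stabiliser of a fibre class is conjugate to $J$. Line classes are points of $\HH^\infty$, and fibre classes give points of $\partial\HH^\infty$.

A surface $S$ is \emph{del Pezzo} if $-K_S$ is ample. It is then $\PP^1\times \PP^1$ or the blow-up of at most $8$ points of $\PP^2$ in general position, so its Picard rank $\rho(S)$ is at most $9$. Its irreducible curves of negative self-intersection are $(-1)$-curves, and the contraction of such a curve gives again a del Pezzo surface.

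\begin{lemma}\label{Lem:Aut}
Let $S$ be a del Pezzo surface. The group $\Aut(S)$ is virtually solvable if $\rho(S)\ge 3$, and finite if $\rho(S)\ge 5$.
\end{lemma}
\begin{proof}
The lattice $K_S^\perp$ is negative definite, so a finite index subgroup of $\Aut(S)$ acts trivially on $\Pic(S)$. It preserves each $(-1)$-curve, and thus descends to a subgroup of $\PGL_3(k)$ which fixes $\rho(S)-1$ points in general position. A group fixing two points preserves a flag, and a group fixing four points in general position is trivial.
\end{proof}

\section{Ample classes and the Noether--Fano inequality}

In this section we fix a marked surface $Y$, with ample cone $\Amp(Y)\subset \Pic(Y)\otimes\RR$. For $H\in \Amp(Y)$ and $m\in\M(Y)$, we put
$$\mu(H)=\min_{m'\in \M(Y)}\frac{H\cdot m'}{w(m')},\qquad
V_m=\Big\{H\in \Amp(Y)\ \Big|\ \frac{H\cdot m}{w(m)}=\mu(H)\Big\}.$$

\begin{lemma}\label{Lem:Finite}
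The minimum $\mu(H)$ exists and is positive. If $Q\subset \Amp(Y)$ is a compact convex polytope, only finitely many of the sets $V_m\cap Q$ are non-empty, and these are convex polytopes which cover $Q$.
\end{lemma}
\begin{proof}
Fix a norm on $\Pic(Y)\otimes \RR$. Nef classes lie in the closed cone of curves. By Kleiman's criterion and compactness, there is $\varepsilon>0$ such that $H\cdot m\ge \varepsilon\|m\|$ for all $H\in Q$ and all nef classes $m$. Fix $m_0\in \M(Y)$. Since Mori classes are integral, only finitely many of them satisfy $H\cdot m/w(m)\le H\cdot m_0/w(m_0)$ for some $H\in Q$. On $Q$, the function $\mu$ is thus the minimum of finitely many positive linear functions, and all the assertions follow.
\end{proof}

If $Y$ is del Pezzo, then $-K_Y$ belongs to every $V_m$, so $\M(Y)$ is finite. The next proposition, a form of the Noether--Fano inequality, shows that del Pezzo surfaces account for all the intersections between the regions $V_m$.

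\begin{proposition}\label{Prop:Regions}
Let $\sigma\subset \M(Y)$ be finite and non-empty. The following conditions are equivalent:
\begin{enumerate}
\item $\bigcap_{m\in \sigma}V_m\neq\emptyset$;
\item either $\sigma$ consists of a single fibre class, or $\sigma\subset \M(S)$ for some del Pezzo surface $S$ dominated by $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (1), and take $H$ in the intersection, rescaled so that $\mu(H)=1$. By Lemma~\ref{Lem:Mori}(2),
\begin{equation}\label{Eq:NF}
(K_Y+H)\cdot m\ge 0\ \text{ for all } m\in \M(Y),\ \text{ with equality for } m\in\sigma.
\end{equation}
Starting from $(Y_0,H_0)=(Y,H)$, we construct surfaces $Y_i$ dominated by $Y$, such that the push-forward $H_i$ of $H$ to $Y_i$ is ample.

Suppose that $K_{Y_i}+H_i$ is not nef. By the cone theorem, it is negative on some $K_{Y_i}$-negative extremal ray. Such a ray is spanned by a $(-1)$-curve, by a fibre of a $\PP^1$-bundle structure on $Y_i$, or by a line of $Y_i\simeq\PP^2$ \cite[Theorems 1.24 and 1.28]{KM}. In the last two cases it is spanned by some $m\in \M(Y_i)\subset \M(Y)$. But then $(K_{Y_i}+H_i)\cdot m=(K_Y+H)\cdot m\ge 0$ by \eqref{Eq:NF}, which is impossible. The ray is thus spanned by a $(-1)$-curve $e_i$, and we let $Y_i\to Y_{i+1}$ be its contraction. Nakai's criterion shows that the push-forward of an ample divisor is ample, and this extends to real classes by linearity. So $H_{i+1}$ is ample, and
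$$K_{Y_i}+H_i=K_{Y_{i+1}}+H_{i+1}+a_ie_i,\qquad a_i=-(K_{Y_i}+H_i)\cdot e_i>0.$$

The process stops at a surface $S=Y_r$ on which $P=K_S+H_r$ is nef. We obtain
$$K_Y+H=P+\sum_{i<r} a_ie_i,\qquad \Pic(Y)=\Pic(S)\oplus\bigoplus_{i<r}\ZZ e_i,$$
where the direct sum is orthogonal and the classes $e_i$ are effective on $Y$. Each $m\in \sigma$ is nef and orthogonal to $K_Y+H$. It is therefore orthogonal to $P$ and to every $e_i$, and in particular $\sigma\subset \M(S)$. Suppose that $\sigma$ is not a single fibre class. Then $D=\sum_{m\in\sigma}m$ satisfies $D^2>0$ by Lemma~\ref{Lem:Mori}(3). As $P\cdot D=0$ and $P^2\ge 0$, the Hodge index theorem gives $P=0$. Hence $-K_S=H_r$ is ample, and (2) holds.

For the converse, fix an ample class $A$ on $Y$. Suppose first that $\sigma=\{f\}$, where $f$ is a fibre class, and put $H=A+tf$ with $t>0$. The number $H\cdot f$ does not depend on $t$, whereas $H\cdot m/w(m)\ge t/3$ for all other $m\in \M(Y)$, by Lemma~\ref{Lem:Mori}(3). So $H\in V_f$ for large $t$.

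Suppose now that $\sigma\subset\M(S)$, where $\pi\colon Y\to S$ is a morphism to a del Pezzo surface. Write $A=\pi_*A-E$, where $E$ is a combination of $\pi$-exceptional curves. For small $\varepsilon>0$, the class
$$H=-K_S-\varepsilon E=(-K_S-\varepsilon \pi_*A)+\varepsilon A$$
is the sum of a nef class and an ample class of $Y$, so it is ample. Every $\pi$-exceptional curve has a positive coefficient in $K_Y-K_S$. For small $\varepsilon$, the class $K_Y+H=K_Y-K_S-\varepsilon E$ is therefore effective and $\pi$-exceptional. It is non-negative on $\M(Y)$ and zero on $\M(S)$. Hence $\mu(H)=1$, and $H\in V_m$ for all $m\in\sigma$.
\end{proof}

\section{A contractible complex of dimension eight}\label{Sec:Complex}

The nerve of the covering $(V_m)$ can have very large dimension. We now replace it by a smaller complex with the same homotopy type.

\begin{definition}
Let $\D$ be the set of all marked del Pezzo surfaces and all fibre classes. We order it by declaring that $S'\le S$ if $S$ dominates $S'$, and that $f<S$ if $f\in \Pic(S)$; fibre classes are minimal elements. We denote by $X$ the simplicial complex whose $p$-simplices are the chains $x_0<\dots<x_p$ of $\D$.
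\end{definition}

The group $\Bir(\PP^2)$ acts on $X$, and the stabiliser of a simplex fixes each of its vertices. If we give rank $1$ to the fibre classes, the Picard rank increases strictly along every chain. Thus, for a simplex $x_0<\dots<x_p$ with $p\ge 1$,
\begin{equation}\label{Eq:Rank}
x_p \text{ is a del Pezzo surface and }\ p+1\le \rho(x_p)\le 9.
\end{equation}
In particular, $\dim X\le 8$.

For a fibre class $f$ we set $\M(f)=\{f\}$, so that $\M(x)$ is a finite non-empty set for each $x\in\D$. For a marked surface $Y$, let $\D(Y)\subset \D$ consist of the del Pezzo surfaces dominated by $Y$ and of the fibre classes in $\Pic(Y)$. Let $X(Y)\subset X$ be the subcomplex spanned by $\D(Y)$, and let $N(Y)$ be the nerve of the covering $(V_m)_{m\in\M(Y)}$ of $\Amp(Y)$. By Proposition~\ref{Prop:Regions}, the simplices of $N(Y)$ are the non-empty subsets of the sets $\M(x)$ with $x\in\D(Y)$.

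\begin{lemma}\label{Lem:Join}
For each simplex $\sigma$ of $N(Y)$, the set $\{x\in \D(Y)\mid \sigma\subset \M(x)\}$ has a smallest element $j(\sigma)$.
\end{lemma}
\begin{proof}
If $\sigma$ is a single fibre class $f$, we take $j(\sigma)=f$. Otherwise the set consists of surfaces, and the nef class $D=\sum_{m\in\sigma}m$ satisfies $D^2>0$. Choose a surface $S$ of minimal Picard rank in the set.

Suppose that $D\cdot e=0$ for some irreducible curve $e\subset S$. Then $e^2<0$ by the Hodge index theorem, so $e$ is a $(-1)$-curve. It is orthogonal to each $m\in\sigma$, so its contraction gives an element of the set of smaller rank, a contradiction. By Nakai's criterion, $D$ is thus ample on $S$. Any other element $S'$ of the set satisfies $D\in\Pic(S')$, and dominates $S$ by Lemma~\ref{Lem:Mori}(1).
\end{proof}

\begin{proposition}\label{Prop:Contractible}
The complex $X$ is contractible.
\end{proposition}
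\begin{proof}
We use two standard facts \cite[\S 10]{Bjo}. First, the nerve of a finite family of compact convex polytopes has the homotopy type of their union. Second, two order-preserving maps of posets, one of which is everywhere less than or equal to the other, induce homotopic maps on the complexes of chains.

Let $Y$ be a marked surface, and write $\Amp(Y)$ as an increasing union of compact convex polytopes $Q_i$. By Lemma~\ref{Lem:Finite} and the first fact, the nerve of the covering $(V_m\cap Q_i)_m$ of $Q_i$ is contractible. The complex $N(Y)$ is the increasing union of these nerves, so it is contractible too.

The maps $\sigma\mapsto j(\sigma)$ and $x\mapsto \M(x)$, between the poset of simplices of $N(Y)$ and $\D(Y)$, preserve the order and satisfy
$$\sigma\subset \M(j(\sigma)),\qquad j(\M(x))\le x.$$
By the second fact they are homotopy inverse to each other, so $X(Y)$ is contractible. Every finite subcomplex of $X$ lies in some $X(Y)$, and the result follows.
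\end{proof}

\section{Subgroups of a lattice and the proof of Theorem~\ref{Thm:General}}\label{Sec:Lattice}

Throughout this section, $\Gamma$ is a torsion-free lattice in the identity component of $\SO(n,1)$. We need the following classical facts (see \cite[Chapters 5 and 12]{Rat}). A subgroup of $\Gamma$ is virtually solvable if and only if it has a finite orbit in $\partial\HH^n$. Such a subgroup is trivial, or is generated by a loxodromic element, or has all its non-trivial elements parabolic with a common fixed point. A loxodromic element of $\Gamma$ never fixes a parabolic point.

Let $\mathcal{C}\subset\partial\HH^n$ be the set of parabolic points of $\Gamma$, which is empty exactly when $\Gamma$ is cocompact. We remove from $\HH^n$ a $\Gamma$-invariant family of open horoballs with disjoint closures, centred at the points of $\mathcal{C}$, and call the result $\Omega$. It is contractible, its boundary components are horospheres, and $\Gamma\backslash\Omega$ is a compact orientable manifold. For a subgroup $A\subset\Gamma$, we put
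$$h_q(A)=H_q(A\backslash\Omega,\,A\backslash\partial\Omega;\ZZ).$$
Assertion (2) below is a rank one counterpart of the vanishing for Steinberg modules used in \cite[\S 2]{Zha}.

\begin{lemma}\label{Lem:Homology}
Let $A$ be a subgroup of $\Gamma$.
\begin{enumerate}
\item We have $h_n(A)\neq 0$ if and only if $A$ has finite index in $\Gamma$.
\item If $A$ is virtually solvable, then $h_q(A)=0$ for $q\ge 2$. If $A$ is trivial and $\Gamma$ is cocompact, then also $h_1(A)=0$.
\item If $h_{n-1}(A)\neq 0$, the cohomological dimension of $A$ is at least $n-2$, and at least $n-1$ if $\Gamma$ is cocompact.
\end{enumerate}
\end{lemma}
\begin{proof}
The quotient $A\backslash\Omega$ is a connected orientable $n$-manifold, which is compact if and only if $A$ has finite index. This gives (1).

If $\Gamma$ is cocompact, then $h_q(A)=H_q(A;\ZZ)$, and a virtually solvable subgroup is trivial or infinite cyclic. Both (2) and (3) follow in this case.

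Assume that $\Gamma$ is not cocompact, and define an $A$-module $\Delta$ by the exact sequence
\begin{equation}\label{Eq:Delta}
0\to \Delta\to \ZZ[\mathcal{C}]\to\ZZ\to 0.
\end{equation}
The singular complex $C_*(\Omega,\partial\Omega)$ consists of free $\ZZ A$-modules. Since $\Omega$ and the horospheres are contractible, its homology is $\Delta$ in degree $1$ and vanishes in all other degrees. Hence
$$h_q(A)\simeq H_{q-1}(A;\Delta),$$
which proves (3).

Let $A$ be virtually solvable. If it fixes some $c\in\mathcal{C}$, it acts freely on $\mathcal{C}\setminus\{c\}$. Then $\Delta\simeq \ZZ[\mathcal{C}\setminus\{c\}]$ is a free $\ZZ A$-module, and $h_q(A)=0$ for $q\ge 2$. Otherwise $A$ is generated by a loxodromic element and acts freely on $\mathcal{C}$. The long exact sequence of \eqref{Eq:Delta} then gives $H_{q-1}(A;\Delta)\simeq H_q(A;\ZZ)=0$ for $q\ge 2$.
\end{proof}

Given an embedding of $\Gamma$ into $\Bir(\PP^2)$, we write $\Gamma_\tau$ for the stabiliser in $\Gamma$ of a simplex $\tau$ of $X$. The contractibility of $X$ is used in the following way.

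\begin{proposition}\label{Prop:Simplex}
For every embedding of $\Gamma$ into $\Bir(\PP^2)$, there is a simplex $\tau$ of $X$, of some dimension $p\le 8$, such that $h_{n-p}(\Gamma_\tau)\neq 0$.
\end{proposition}
\begin{proof}
We use the two spectral sequences of the double complex
$$C_p(X)\otimes_{\ZZ\Gamma}C_q(\Omega,\partial\Omega),$$
as in \cite[VII.7]{Bro}. The modules $C_q(\Omega,\partial\Omega)$ are free, and $C_*(X)$ is a resolution of $\ZZ$ by Proposition~\ref{Prop:Contractible}. The homology of the total complex is therefore $h_*(\Gamma)$.

Stabilisers fix simplices pointwise, so $C_p(X)=\bigoplus_\tau \ZZ[\Gamma/\Gamma_\tau]$, where $\tau$ runs over representatives of the orbits of $p$-simplices. Taking homology first in the direction of $q$, we obtain
$$E^1_{p,q}=\bigoplus_{\dim\tau=p}h_q(\Gamma_\tau)\ \Longrightarrow\ h_{p+q}(\Gamma).$$
Since $h_n(\Gamma)\neq 0$, one of the terms $E^1_{p,n-p}$ is non-zero.
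\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:General}]
It suffices to prove the theorem for a finite index subgroup. By Selberg's lemma, we may thus assume that the lattice $\Gamma$ is as above. Let $\tau=(x_0<\dots<x_p)$ be given by Proposition~\ref{Prop:Simplex}. There are three cases.

Suppose that $p\ge 2$. By \eqref{Eq:Rank} and Lemma~\ref{Lem:Aut}, the group $\Gamma_\tau\subset\Aut(x_p)$ is virtually solvable. Lemma~\ref{Lem:Homology}(2) gives $n-p\le 1$. Since $n\ge 9$ and $p\le 8$, we get $n=9$ and $p=8$, so $\Gamma$ is cocompact by hypothesis. As $\rho(x_8)=9$, the group $\Gamma_\tau$ is finite, hence trivial. Then $h_1(\Gamma_\tau)=0$ by Lemma~\ref{Lem:Homology}(2), a contradiction.

Suppose that $p=0$. By Lemma~\ref{Lem:Homology}(1), $\Gamma_\tau$ has finite index in $\Gamma$. It permutes the finite non-empty set $\M(x_0)$, so a finite index subgroup of $\Gamma$ fixes a Mori class. This is case (a).

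Suppose finally that $p=1$, so that $h_{n-1}(\Gamma_\tau)\neq0$. By Lemma~\ref{Lem:Homology}, the group $\Gamma_\tau$ is not virtually solvable, and its cohomological dimension satisfies the bound of~(b). By \eqref{Eq:Rank} and Lemma~\ref{Lem:Aut}, the surface $x_1$ has Picard rank $2$, so it is $\FF_1$ or $\PP^1\times\PP^1$. Let $C\subset \Gamma_\tau$ be the subgroup, of index at most $2$, which preserves each ruling. It has the same cohomological dimension as $\Gamma_\tau$ \cite[VIII.3.1]{Bro}.

It remains to embed $C$ into $\PGL_2(k)$. Every virtually solvable normal subgroup of $C$ is trivial. Indeed, a non-trivial one would have exactly one or two fixed points in $\partial\HH^n$, and $C$ would permute these points and be virtually solvable.

If $x_1\simeq\FF_1$, the kernel of the action of $\Aut(\FF_1)$ on the base of the ruling is solvable, so $C$ acts faithfully on this base. If $x_1\simeq\PP^1\times\PP^1$, the kernels $N_1,N_2$ of the two projections $C\to\PGL_2(k)$ commute with each other. If $N_2$ contains an element $g\neq 1$, then $N_1$ permutes the one or two fixed points of $g$ in $\partial\HH^n$. It is then virtually solvable, hence trivial. One of the two projections is therefore injective, and (b) holds.
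\end{proof}

\section{The group $\Or(9,1;\ZZ)$ and the proof of Theorem~\ref{Thm:Nine}}

Let $Y$ be the blow-up of ten points of $\PP^2$. The lattice $K_Y^\perp\subset\Pic(Y)$ is the even unimodular lattice of signature $(1,9)$, and its Weyl group has index $2$ in $\Or(K_Y^\perp)$. We use the following result of Coble and Harbourne \cite[\S 1.4 and Main Theorem]{CD}:

\smallskip
\emph{The image of $\Aut(Y)$ has finite index in the Weyl group if the ten points are the nodes of a general rational sextic $($in characteristic $0)$, or are general smooth points of a cuspidal cubic $($in characteristic $p>0)$.}
\smallskip

Here ``general'' is a non-empty Zariski open condition, so such a surface exists over every algebraically closed field. The following consequence is essentially classical.

\begin{proposition}\label{Prop:Examples}
A finite index subgroup $\Lambda$ of $\Or(9,1;\ZZ)$ embeds into $\Bir(\PP^2)$ as a discrete subgroup. Every subgroup of $\Lambda$ which is not virtually abelian is non-elementary.
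\end{proposition}
\begin{proof}
Take $Y$ as above. An automorphism acting trivially on $K_Y^\perp$ acts trivially on $\Pic(Y)=\ZZ K_Y\oplus K_Y^\perp$. It thus comes from an element of $\PGL_3(k)$ fixing the ten points. By B\'ezout's theorem, no four of these points are collinear. The fixed locus of a non-trivial projective transformation lies in the union of a line and a point, so $\Aut(Y)\to\Or(K_Y^\perp)$ is injective.

Up to the sign of the form, $K_Y^\perp$ is the sum of a hyperbolic plane and of $E_8$. Since $E_8$ and $\ZZ^8$ both contain $D_8$ with finite index, this form is equivalent over $\QQ$ to $-x_0^2+x_1^2+\dots+x_9^2$. Hence a finite index subgroup $\Lambda$ of $\Or(9,1;\ZZ)$ is identified with a subgroup of $\Aut(Y)$.

The group $\Aut(Y)$ acts properly on the hyperbolic space $\HH^{10}\subset\HH^\infty$ of $\Pic(Y)\otimes\RR$, since it acts faithfully by integral matrices. This space contains $\ell$, so $\Aut(Y)$ is discrete. A subgroup which is not virtually abelian contains two loxodromic isometries of $\HH^{10}$ whose axes have no common endpoint. The only periodic points of a loxodromic isometry in $\HH^\infty\cup\partial\HH^\infty$ are the endpoints of its axis, so this subgroup is non-elementary.
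\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Nine}]
Let $\Gamma\subset\Bir(\PP^2)$ be discrete, non-elementary and isomorphic to a lattice of $\SO(n,1)$. Case (a) of Theorem~\ref{Thm:General} would give a finite orbit in $\HH^\infty\cup\partial\HH^\infty$. Case (b) would give an infinite subgroup of bounded degree, because the automorphism group of a del Pezzo surface is an algebraic group. Both are excluded, so $n\le 9$, and $n\le 8$ if the lattice is cocompact.

If $k=\overline{\FF}_p$, a finitely generated subgroup of $\Bir(\PP^2)$ is defined over a finite field, and so has finitely many elements of each degree. Lattices are finitely generated, so discreteness is automatic in this case.

Conversely, let $2\le n\le 9$. The group $\SO(n,1;\ZZ)$ is a lattice of $\SO(n,1)$ and a subgroup of $\Or(9,1;\ZZ)$. By Proposition~\ref{Prop:Examples}, its intersection with $\Lambda$ is a lattice with a discrete non-elementary embedding.

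The cocompact examples come from restriction of scalars. Let $\varphi=(1+\sqrt5)/2$, let $2\le n\le 4$, and put
$$q_n=-\varphi x_0^2+x_1^2+\dots+x_n^2.$$
This form has signature $(n,1)$ and its Galois conjugate is positive definite. Hence $\SO(q_n;\ZZ[\varphi])$ is a cocompact lattice of $\SO(n,1)$ \cite[\S 12.8]{Rat}. Define $t\colon\ZZ[\varphi]\to\ZZ$ by $t(a+b\varphi)=a$. From $\varphi^2=\varphi+1$ we get
$$t\big((a+b\varphi)^2\big)=a^2+b^2,\qquad t\big(-\varphi(a+b\varphi)^2\big)=a^2-(a+b)^2.$$
So $t\circ q_n$ is the standard diagonal form of signature $(2n+1,1)$ on the free abelian group $\ZZ[\varphi]^{n+1}$. This gives inclusions
$$\SO(q_n;\ZZ[\varphi])\subset\Or(2n+1,1;\ZZ)\subset\Or(9,1;\ZZ),$$
and we intersect with $\Lambda$ as before.
\end{proof}

\end{document}
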